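\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\G}{\mathrm G}
\newcommand{\M}{\mathrm M}
\newcommand{\X}{\mathrm X}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\height}{\mathrm H}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[Theorem]{Example}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Uniform Diophantine approximation]{Uniform Diophantine approximation beyond the Ramanujan exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
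Ghosh, Gorodnik and Nevo approximated every point of a simple algebraic group by rational points, with an exponent $\mathfrak q$ times the pigeonhole exponent. Here $\mathfrak q\ge2$, with equality only when the automorphic spectrum is tempered. We prove unconditionally that $\mathfrak q$ can be replaced by a number strictly smaller than $2$. This holds for anisotropic groups of every type, with a self-dual height and denominators at finitely many places. No constant below $2$ works for all these groups at once.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

By strong approximation, the rational points of a simply connected group stay dense when their denominators are confined to a suitable set of places. We study how fast they approach the targets that are hardest to reach.

Let $K$ be a number field with set of places $V_K$, and let $|\cdot|_v$ be the module of $K_v$. At a complex place this is the square of the usual absolute value, which absorbs the factors $r_v$ of \cite{GGN}. Let $\G$ be a connected, simply connected, absolutely almost simple $K$-group of matrices. Put $d=\dim\G$ and $G_v=\G(K_v)$, and let $G_S$ be the restricted product over $S\subset V_K$. We write $\|\cdot\|_v$ for the maximum norm and $\height(z)=\prod_v\max(1,\|z\|_v)$.

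Take $x\in G_S$, a finite set $S'\subset S$, and $\epsilon_v\in|K_v^\times|_v\cap(0,1)$ for $v\in S'$. Let $\omega_S(x,\epsilon)$ be the least height of a point $z\in\G(K)$ that is integral at the finite places of $S\setminus S'$ and satisfies $\|x_v-z\|_v\le\epsilon_v$ for $v\in S'$. Put
$$Q=\prod_v\epsilon_v^{-1}.$$
Let $\mathfrak a_S$ be the growth exponent, with respect to $\height$, of the number of rational points in bounded subsets of $G_S$. By the pigeonhole principle, $\omega_S$ cannot be uniformly bounded by a power of $Q$ smaller than $Q^{d/\mathfrak a_S}$.

The main theorem of Ghosh, Gorodnik and Nevo \cite[Theorem 1.3]{GGN} assumes that $\G$ is isotropic over $V_K\setminus S$. Its part (ii) states that, for all $x$ in a bounded set and all $S'$,
\begin{equation}\label{eq:ggn}
\omega_S(x,\epsilon)\ll_\delta Q^{\mathfrak q\,d/\mathfrak a_S+\delta}.
\end{equation}
Part (i) gives half of this exponent for almost every $x$. The number $\mathfrak q$ is an integrability exponent of the automorphic representation. It is always at least $2$, it equals $2$ only in the tempered case, and it can grow linearly with the rank.

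Later work has concentrated on almost every point. There the Ramanujan conjecture can be replaced by density estimates in the style of Sarnak and Xue \cite{SX}; see \cite{AB,AJ,FGN,JK}. Optimal almost sure approximation gives the factor $2$ at every point, by multiplying two approximants (see \cite{KV,PS}). So temperedness and density estimates both stop at the factor $2$.

This barrier has been passed for $\mathrm{SL}_n(\mathbb Z)$ by Kamber and Varj\'u \cite{KV}, following Sarnak, through a construction that uses unipotent elements. Sardari \cite{Sard} passed it for quadrics in at least five variables. For anisotropic groups we know of no published unconditional bound below $2$. Sarnak \cite{Sar} asked for one in the case of $\mathrm S^3$, where the expected factor $4/3$ follows from a twisted Linnik conjecture \cite{BKS}. We obtain such a bound in every type.

\begin{example}
Let $p$ be an odd prime and $n\ge2$. There is
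$$\kappa<\frac{n^2-1}{\lfloor n^2/4\rfloor}\le4$$
such that every element of $\mathrm{SU}(n)$ lies within $\epsilon$ of a special unitary matrix over $\mathbb Z[i,1/p]$ with denominator $O(\epsilon^{-\kappa})$.
\end{example}

Call the height \emph{self-dual} if the defining representation of $\G$ is isomorphic to its dual. This is automatic when some Archimedean $G_v$ is compact. It is also automatic unless $\G$ is an inner form of type $A_r$ ($r\ge2$), $D_r$ ($r$ odd) or $E_6$.

\begin{Theorem}\label{th:main}
Suppose that $\G$ is anisotropic over $K$, that the height is self-dual, and that $V_K\setminus S$ is a finite set over which $\G$ is isotropic. Then there is $\theta<2$ such that, for every bounded $\Omega\subset G_S$,
$$\omega_S(x,\epsilon)\ll_\Omega Q^{\theta\,d/\mathfrak a_S}$$
uniformly over $x\in\Omega$, finite $S'\subset S$, and $(\epsilon_v)_{v\in S'}$.
\end{Theorem}

We deduce this from a statement that involves no height. Fix a place $w$ with $G_w$ noncompact. Let $W_w$ be the relative Weyl group and $\rho$ the half-sum of the positive roots. Let $a(g)$ be the Cartan projection of $g\in G_w$, normalised so that $a(\mu(s))=\mu\log|s|_w$ for a dominant cocharacter $\mu$ and $|s|_w\ge1$. Call a vector $\mu$ \emph{symmetric} if $-\mu$ lies in its Weyl orbit. For dominant $\mu\neq0$ put
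$$B_\mu(t)=\Big\{g\in G_w:\ a(g)\in\frac t{\rho(\mu)}\conv(W_w\mu)\Big\}.$$
This set has volume $e^{2t+o(t)}$. A \emph{scale} is a family $\epsilon_v\in|K_v^\times|_v\cap(0,1]$, $v\ne w$, with almost all terms equal to $1$. We set
$$\cO_v(\epsilon_v)=\{g\in G_v:\|g-e\|_v\le\epsilon_v\},\qquad\cO(\epsilon)=\prod_{v\ne w}\cO_v(\epsilon_v).$$

\begin{Theorem}\label{th:cartan}
Let $\G$ be anisotropic over $K$, and let $\mu\ne0$ be a symmetric dominant $K_w$-cocharacter. There is $c>0$ with the following property. For $x$ in a bounded subset of $G_{V_K\setminus\{w\}}$ and every scale with $Q$ sufficiently large, some $z\in\G(K)$ satisfies
$$z\in x\cO(\epsilon)\quad\text{and}\quad z_w\in B_\mu\big((1-c)\,d\log Q\big).$$
\end{Theorem}

\begin{remark}
We show in \S\ref{sec:sharp} that no constant $\theta<2$ works for all groups, and that Theorem \ref{th:main} fails if $V_K\setminus S$ is allowed to be infinite. We do not determine the best $\theta$ for a given group, and we do not treat $K$-isotropic groups. The saving $2-\theta$ is small and we have not computed it. The implied constants are ineffective, because we use the Brauer--Siegel theorem.
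\end{remark}

The proof studies the spectral measure that links the identity to $x$. If $x$ has no approximant, this measure annihilates all Hecke operators supported in a large ball. We bound its non-tempered part by a density estimate (\S\ref{sec:density}) and its total mass by amplification at auxiliary primes (\S\ref{sec:amp}). A suitably signed Hecke operator then isolates the trivial representation and gives a contradiction (\S\ref{sec:proof}). Amplification fails when conjugation by $x$ is very close to a rational automorphism of small height. For such $x$ we construct the approximant from its conjugacy invariants (\S\ref{sec:res}).

\section{Examples}

\subsection{The three-sphere}
Take for $\G$ the Hamilton quaternions of norm one, and let $p$ be odd. Then $d=3$ and $\mathfrak a_S=2$. Hence every $x\in\mathrm S^3(\mathbb R)$ lies within $\epsilon$ of some $z\in\mathrm S^3(\mathbb Z[1/p])$ with $\height(z)\ll\epsilon^{-\kappa}$, for a fixed $\kappa<3$. The exponent in \cite[\S2.1]{GGN} is $3+\delta$. Since Theorem \ref{th:main} is uniform in $S'$, every element of $\G(\mathbb Z/q)$ with $(q,2p)=1$ also has a lift of height $O(q^\kappa)$.

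\subsection{The orthogonal group}
Let $n\ge5$ and $p\equiv1\pmod4$. Apply Theorem \ref{th:cartan} to the spin group of the sum of $n$ squares, with $\mu$ proportional to $(1,\dots,1)$. It follows that every $x\in\mathrm{SO}_n(\mathbb R)$ lies within $\epsilon$ of some $z\in\mathrm{SO}_n(\mathbb Z[1/p])$ with
$$\height(z)\ll\epsilon^{-\kappa},\qquad\kappa<\frac{n(n-1)}{\lfloor(n-1)^2/4\rfloor}=4+O(1/n).$$
The exponent in \cite[\S2.2]{GGN} is $2n+O(1)$.

\subsection{Lower bounds}\label{sec:sharp}
Let $\G$ be the unitary group of the standard Hermitian form of rank $n$ over the Hamilton quaternions. Let $V_{\mathbb Q}\setminus S=\{p\}$ with $p$ odd. Define the height by two copies of the exterior algebra of the $2n$-dimensional representation. Then $d=n(2n+1)$ and $\mathfrak a_S=2n$.

Take $x=\exp(C\epsilon Y)$ with $Y$ invertible and $C$ large. If $z$ is within $\epsilon$ of $x$, then $\det(z-1)$ is a nonzero rational number of size $O(\epsilon^{2n})$ and denominator $O(\height(z))$. Thus $\height(z)\gg\epsilon^{-2n}$, which forces
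$$\theta\ge2-\frac2{2n+1}.$$
For $n=1$ the same argument applies to all rational points, that is, to $S=\{\infty\}$. Jacobi's four-square formula gives $\mathfrak a_S=3$ in that case, so $\theta\ge2$.

\section{Semisimple groups, spherical functions and class functions}

\subsection{Conventions}
From now on $\G$, $w$ and $\mu$ are as in Theorem \ref{th:cartan}. The letters $C$ and $c$ denote positive constants depending only on these data, and $\delta>0$ is arbitrarily small. We always take $Q$ large.

Fix a large finite set $R$ of places, containing $w$ and the Archimedean ones, outside which all the fixed algebraic data below have good reduction. We write $O_v$, $k_v$ and $q_v$ for the ring of integers, the residue field and its order. The symbol $C_v$ denotes a constant that equals $1$ for $v\notin R$, and $\cO^+$ denotes a set of the form $\prod_{v\ne w}\cO_v(C_v\epsilon_v)$.

By strong approximation, finitely many rational translates of $\cO(1)$ cover any bounded set. We may therefore assume that $x\in\cO(1)$, and we put $x_w=e$. It is enough to find $z$ in $x\cO^+$, since the $\epsilon_v$ with $v\in R$ can first be shrunk by a constant factor. We note that
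$$B_\mu(t)B_\mu(t')\subset B_\mu(t+t'+C),\qquad\{\|g\|_w\le h\}\subset B_\mu(C\log h)\quad(h\ge2).$$

A \emph{box} in the adeles $\A$ is a product of balls with radii $b_v\in|K_v^\times|_v$, almost all of which are $O_v$. Its \emph{size} is $\prod b_v$. A box contains $O(1+\prod b_v)$ elements of $K$, and at least one if its size exceeds a constant.

\subsection{Spherical functions}
Fix a special maximal compact subgroup $U_w$ of $G_w$. Spherical functions are parametrised, modulo $W_w$, by characters $\lambda\mapsto e^{\nu(\lambda)}$ of the group $\Lambda$ generated by the Weyl conjugates of Cartan projections. Unitary parameters satisfy $-\bar\nu\in W_w\nu$. Let $b^+$ be the dominant conjugate of $b$, and put
$$\varsigma(\nu)=\max_{b\ne0}\frac{\operatorname{Re}\nu(b)}{\rho(b^+)},\qquad P_\lambda(\nu)=\sum_{\lambda'\in W_w\lambda}e^{\nu(\lambda')}.$$
For unitary $\nu$, the dominant conjugate of $\operatorname{Re}\nu$ is fixed by the opposition involution. So the maximum is attained on a fixed finite set of symmetric elements of $\Lambda$.

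Let $\pi$ be the right regular representation on $L^2(\Upsilon)$, where $\Upsilon=\G(K)\backslash\G(\A)$ is compact. We use Clozel's spectral gap \cite{Cl} in two forms (see \cite[\S\S3--4]{GGN}). Both concern the functions of mean zero.
\begin{itemize}
\item All parameters at $w$ satisfy $\varsigma(\nu)\le\varsigma_0$, for some $0<\varsigma_0<1$.
\item Averaging over a bounded set $D\subset G_{V_K\setminus R}$, bi-invariant under $\prod\G(O_v)$, has norm $O(\vol(D)^{-c})$.
\end{itemize}

Define $\psi=\prod_v\psi_v\ge0$ as follows. The factor $\psi_w$ is a fixed nonzero, smooth, compactly supported, bi-$U_w$-invariant function. For finite $v\ne w$, the factor $\psi_v$ is the indicator of $\cO_v(\epsilon_v)$. For Archimedean $v\ne w$, it is a fixed smooth bump function of $g-e$, rescaled to be supported in $\cO_v(\epsilon_v)$. Then $\int\psi\asymp Q^{-d}$. The functions
$$\Psi_x(y)=Q^{d/2}\sum_{\gamma\in\G(K)}\psi(x^{-1}\gamma y)$$
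have norm $\asymp1$ in $L^2(\Upsilon)$, and unfolding gives
\begin{equation}\label{eq:unfold}
\langle\pi(g)\Psi_x,\Psi_{x'}\rangle=Q^d\sum_{\gamma\in\G(K)}\int\psi(x^{-1}\gamma x'yg)\psi(y)\,dy.
\end{equation}

Let $m_{x,x'}$ be the spectral measure of the pair $(\Psi_x,\Psi_{x'})$ for the spherical Hecke algebra at $w$. Then
\begin{equation}\label{eq:meas}
m_{x,e}(\{\rho\})\asymp Q^{-d},\qquad|m_{x,e}|\le m_{x,x}+m_{e,e}.
\end{equation}
Let $b$ be symmetric, and let $P$ be a linear combination of functions $P_\lambda$ with $\lambda\in\conv(W_wb)$. We have
\begin{equation}\label{eq:pretrace}
\Big|\int P\,dm_{x,x'}\Big|\ll\sup_{\operatorname{Re}\nu=0}|P(\nu)|\sum_{\substack{\gamma\in\G(K),\ x^{-1}\gamma x'\in\cO^+\\a(\gamma_w)\in\conv(W_wb)+O(1)}}\Xi(\gamma_w),
\end{equation}
where $\Xi$ is Harish-Chandra's function. Indeed, by \eqref{eq:unfold} the kernel at $w$ is the function with spherical transform $|\widehat\psi_w|^2P$. The inversion formula bounds it by a multiple of $\Xi$. Its support is controlled by the triangularity of the Satake transform \cite[\S4]{Car} or by the Paley--Wiener theorem for convex sets \cite{An}. We also recall that
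$$\Xi(g)\ll e^{-\rho(a(g))}(1+|a(g)|)^C.$$

\subsection{Class functions near the identity}\label{sec:class}
Fix a maximal torus $\mathrm T$ of $\G$ over $\bar K$, with Lie algebra $\mathfrak t$, Weyl group $W$, rank $r$ and $N$ positive roots. Number the fundamental weights $\varpi_i$ as in \cite{Bou}. The degrees of $W$ have sum $N+r$, and $d=2N+r$.

In the classical types let $\chi_i$ be the character of the $i$-th exterior power of the standard representation, or the spin or half-spin character at a spin node. In the exceptional types let $\chi_i$ be the class function that restricts on $\mathrm T$ to the sum of the orbit $W\varpi_i$. The centre acts on $\chi_i$ through $\varpi_i$, and the Galois group permutes the $\chi_i$. By Steinberg \cite{St}, the map $\chi=(\chi_1,\dots,\chi_r)$ identifies $\mathrm T/W$ with affine space. In every characteristic, the points of a fibre at which $\chi$ is smooth form one geometric conjugacy class.

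A \emph{block} is an orbit of the automorphism group of the Dynkin diagram. The span of the $\chi_i$ in a block is defined over $K$. Order the blocks and list $K$-bases of their spans as $f_1,\dots,f_r$. We call the list a \emph{triangular system} if there are polynomials $F_j$ over $K$ and a permutation $(e_j)$ of the degrees such that
$$\Pi_j=f_j-F_j(f_1,\dots,f_{j-1})$$
vanishes to order at least $e_j$ at the identity.

The $\Pi_j$ are then coordinates on $\mathrm T/W$, so they generate the maximal ideal of $\bar K[[\mathfrak t]]^W$. Comparing degrees shows that their terms $p_j$ of degree $e_j$ freely generate $K[\mathfrak g]^{\G}$.

\begin{Prop}\label{p:tri}
There is a triangular system with the following property. Let $b$ be a symmetric dominant real coweight with $\rho(b)=d$, and put $t_i=\varpi_i(b)$. Then $t_i>e_j$ whenever $\chi_i$ and $f_j$ belong to the same block.
\end{Prop}

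\begin{proof}
It suffices to check the inequalities on the extreme rays of the cone of such $b$. The existence of $F_j$ is a linear problem, so it can be verified over $\bar K$.

\emph{Type $A_{n-1}$.} Write
$$\det(u-g)=(u-1)^n+\sum_{j=2}^nc_j(g)\,u^{\lfloor j/2\rfloor}(u-1)^{n-j}.$$
Expansion at $u=1$ shows that $c_j$ vanishes to order exactly $j$. The terms with $j>2i+1$ contain none of the monomials $u^k,u^{n-k}$ with $k\le i$. So, modulo constants, the blocks $\{k,n-k\}$ with $k\le i$ span the same space as the $c_j$ with $j\le2i+1$. The filtration by order of vanishing is defined over $K$. We obtain a system with $e_j=j+1$.

On the extreme ray indexed by $m\le n/2$ we have
$$t_i=\frac{(n^2-1)\min(i,m)}{m(n-m)}\ge\min\big(n+1,\ 4i(1-n^{-2})\big)\qquad(i\le n/2).$$
This exceeds $\min(2i+1,n)$.

\emph{Types $B_r$, $C_r$, $D_r$.} Let $x_k^{\pm1}$, $1\le k\le r$, be the paired eigenvalues in the standard representation. Let $s_i$ be the $i$-th elementary symmetric function of the numbers $x_k+x_k^{-1}-2$. It vanishes to order $2i$. At a non-spin node, $s_i-\chi_i$ is a combination of $1,\chi_1,\dots,\chi_{i-1}$.

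Put $A_\pm=\prod_k(x_k^{1/2}\pm x_k^{-1/2})$. In type $B$ the spin character is $A_+$. In type $D$ the sum and difference of the half-spin characters are $A_\pm$, and we rescale $A_-$ to make it $K$-rational. Since $A_+^2=\sum_k4^{r-k}s_k$, the function $A_+^2-\sum_{k\le i}4^{r-k}s_k$ vanishes to order $2i+2$. This gives the following systems.
$$\begin{array}{lll}
C_r:&\chi_1,\dots,\chi_r,&\text{orders }2,4,\dots,2r;\\
B_r:&A_+,\chi_1,\dots,\chi_{r-1},&\text{orders }2,4,\dots,2r;\\
D_r\ (r\ge5):&A_+,A_-,\chi_1,\dots,\chi_{r-2},&\text{orders }2,r,4,\dots,2r-2.
\end{array}$$
In type $D_4$ take first $\chi_1+\chi_3+\chi_4$, then a $K$-basis of the span of the differences of these three characters, and then $\chi_2$. The orders are $2,4,4,6$.

Put $h=2r+1$, $2r$, $2r-1$ in types $C$, $B$, $D$ respectively. On the extreme ray with $m$ nonzero coordinates, the non-spin nodes have
$$t_i=\frac{2d\min(i,m)}{m(h-m)}.$$
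For $m\le i$ this is at least $2r+1$. For $m\ge i$ it is at least $3i$ in type $C$, more than $4i$ in type $B$, and at least $(4+\frac2{r-1})i$ in type $D$. A spin node has $t_i=d/(h-m)$, or in type $D$ possibly $t_i=(2r-1)(r-2)/(r-1)$. Both values exceed $r$. The required inequalities follow. We record for later that $t_{r-2}\ge2r+1$ in type $D$.

\emph{Exceptional types.} Order the basic invariants by degree. Consider the invertible matrix of the linear terms of the $f_j$ in these invariants. If its leading principal minors are nonzero, then $f_1,\dots,f_{j-1}$ and the last $r-j+1$ invariants are formal coordinates. Expanding $f_j$ in them and truncating gives a triangular system with increasing $e_j$.

In the degrees $k$ listed below, every decomposable invariant is divisible by the quadratic one. So, up to a factor depending on $k$, the entry of $\chi_i$ in degree $k$ is $|W\varpi_i|\,h_k(\varpi_i)$, where $h_k$ is the harmonic invariant of degree $k$. Explicitly,
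$$h_k(y)=|y|^k\sum_{\alpha\text{ long}}C_k^{(r/2-1)}\big(\cos\angle(y,\alpha)\big),$$
with Gegenbauer polynomials $C_k^{(r/2-1)}$. The values of $h_k(\varpi_i)/|\varpi_i|^2$, up to a factor in each row, are as follows. For $k=2$ they all equal $1$.
$$\begin{array}{c|c|c|l}
&\text{nodes }i&k&\text{values}\\\hline
F_4&4,1,3&6&1,\ -4,\ 1\\
&&8&1,\ 8,\ -13\\\hline
E_6&1,2,3&6&2,\ -3,\ -1\\
&&8&10,\ 45,\ -53\\\hline
E_7&7,1,2,6&6&3,\ -2,\ -2,\ 3\\
&&8&3,\ 10,\ -11,\ -11\\
&&10&3,\ -2,\ 28,\ -37\\\hline
E_8&8,1,7,2&8&3,\ -4,\ 9,\ -18\\
&&12&7,\ 84,\ -279,\ 238\\
&&14&3,\ -88,\ -153,\ 1368
\end{array}$$
With the row of ones placed on top, all leading minors are nonzero. In types $E_7$ and $E_8$ the remaining nodes can be ordered so as to keep the minors nonzero, because the full matrix is invertible.

In type $E_6$ we use $\chi_1\pm\chi_6$, $\chi_2$, $\chi_3\pm\chi_5$, $\chi_4$, suitably rescaled. The matrix splits according to the parity of the degree. The first odd entry is a multiple of
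$$\sum_{\lambda\in W\varpi_1}\langle\lambda,\varpi_1\rangle^5=(4^5+16-10\cdot2^5)/3^5\ne0.$$

Finally, $t_i/d$ is at least the smallest ratio between the coefficients of a simple root in $\varpi_i$ and in $\rho$. In type $E_6$ we first average $\varpi_i$ over its block. The plates of \cite{Bou} give the bounds below. After a semicolon the matching of nodes with degrees is unspecified.
\begin{equation}\label{eq:table}
\begin{array}{c|l|l|l}
&\text{nodes}&\text{lower bounds for }t_i&\text{degrees }e_j\\\hline
G_2&1,2&4,8&2,6\\
F_4&4,1,3,2&6,9,13,18&2,6,8,12\\
E_6&1,6,2,3,5,4&7,7,9,14,14,19&2,5,6,8,9,12\\
E_7&7,1,2,6;3,5,4&7,9,14,15;19,23,29&2,6,8,10;12,14,18\\
E_8&8,1,7,2;6,3,5,4&10,17,21,25;32,34,42,51&2,8,12,14;18,20,24,30
\end{array}
\end{equation}
The inequalities hold for every matching.
\end{proof}

\section{The density estimate}\label{sec:density}

Sarnak and Xue \cite{SX} counted lattice points in rank one by first counting their traces; see also \cite{FHMM}. We follow this plan, with the map $\chi$ in place of the trace.

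Fix a symmetric dominant $b$ for $G_w$ with $\rho(b)=d$. Let $\Gamma_b$ be the set of $\gamma\in\G(K)\cap\cO^+$ with
$$a(\gamma_w)\in(\log Q)\conv(W_wb)+O(1).$$
Its elements are semisimple because $\G$ is anisotropic. They satisfy $|\chi_i(\gamma)|_w\ll Q^{t_i}$, where $\sum t_i=d$.

\subsection{The number of conjugacy classes}
Write $N_\M$ for the number of positive roots of a Levi subgroup $\M$.

\begin{Lemma}\label{l:classes}
The centraliser of each $\gamma\in\Gamma_b$ is a Levi subgroup over $\bar K$. The elements of $\Gamma_b$ with centraliser conjugate to $\M$ lie in $O(Q^{N-N_\M})$ geometric conjugacy classes.
\end{Lemma}

\begin{proof}
Let $\mathrm Y\subset\mathrm T$ be a fixed closed subset not containing $e$. Some class function over $K$ vanishes on $\mathrm Y$ and equals $1$ at $e$. For large $Q$ there is a place $v$ at which it has no zero on $\cO_v(C_v\epsilon_v)$. So no element of $\Gamma_b$ is conjugate into $\mathrm Y$.

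Apply this to the non-identity components of the intersections of root kernels. It shows that $\gamma$ lies in the connected centre $\mathrm Z_\M$ of its centraliser $\M$, which is therefore a Levi subgroup. Put $l=\dim\mathrm Z_\M$ and $k=r-l$. If $l=0$, then $\gamma=e$.

We shall use two observations. Let $f_1,\dots,f_m$ be $K$-rational class functions such that $f_j-F_j(f_1,\dots,f_{j-1})$ vanishes to order $e_j$.

(A) Suppose that $|f_j|_w\ll Q^{\tau_j}$ on $\Gamma_b$, with $\tau_j\ge e_j$. Once the earlier values are known, $f_j(\gamma)$ lies in a box of size $O(Q^{\tau_j-e_j})$. So the list takes $O(Q^{\sum(\tau_j-e_j)})$ values.

For an initial list of whole blocks of the triangular system, $\sum\tau_j$ may be replaced by the sum of the corresponding $t_i$. Indeed, let $t_B$ be the least $t_i$ in a block $B$. The values of that block at $w$ are covered by $O(\prod_{i\in B}Q^{t_i-t_B})$ cubes of radius $Q^{t_B}$, and $t_B>e_j$ by Proposition \ref{p:tri}.

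(B) Suppose that the leading forms have no common zero in $\operatorname{Lie}\mathrm Z_\M\setminus\{0\}$. Then $(f_1,\dots,f_m)$ is quasi-finite on $\mathrm Z_\M$ outside a closed set not containing $e$. So its value determines the class of $\gamma$ up to $O(1)$ choices.

For $\M=\mathrm T$, the full system gives the exponent $d-(N+r)=N$. Now let $0<l<r$.

\emph{Type $A_{n-1}$.} Use the first $l$ functions. An element of $\operatorname{Lie}\mathrm Z_\M$ has at most $l+1$ distinct eigenvalues. By the Vandermonde determinant it is zero if its first $l+1$ power sums vanish, so (B) applies. These functions carry the $l$ smallest $t_i$, whose mean is at most $d/r=n+1$. The exponent in (A) is therefore at most
$$\sum_{j\le l}(n-j)=N-\frac{k(k+1)}2\le N-N_\M.$$

\emph{Types $B_r$ and $C_r$.} Consider the list $\chi_1,\dots,\chi_l$ and, in type $B$, also the list $A_+,\chi_1,\dots,\chi_{l-1}$. Each has the leading forms of $s_1,\dots,s_l$. On $\operatorname{Lie}\mathrm Z_\M$ the squares of the coordinates take at most $l$ nonzero values, so (B) applies. Since $t_i$ is nondecreasing along the non-spin nodes, one of the lists carries the $l$ smallest $t_i$. The exponent is at most
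$$l(2r+1)-l(l+1)=N-k^2\le N-N_\M.$$

\emph{Type $D_r$.} Suppose first that $N_\M\le3$, and omit the last function of the full system. The nonzero common zeros of the remaining invariants are eigenvectors of Coxeter elements, hence regular. So (B) applies, and the exponent is $N-(t_{r-2}-2r+2)\le N-3$. This covers $k\le2$. It also covers the trialitarian forms, for which no class of Levi subgroups of type $A_3$ is Galois stable.

In the remaining cases $k\ge3$, $N_\M\le k(k-1)$, and both lists of type $B$ are available over $K$. If $t_l\le2r$, the first list has $\sum\tau_j\le2rl$. Otherwise the second has
$$\sum\tau_j=d-\sum_{i=l}^{r-2}t_i-\min(t_{r-1},t_r)\le r(2r-1)-2r(r-1-l)-r=2rl.$$
The exponent is at most $2rl-l(l+1)=N-k(k-1)$.

\emph{Exceptional types.} The values of the full system lie on a fixed subvariety of codimension $k$. Choose the coordinates one at a time. At each step, all but $O(1)$ choices lower the dimension. So the number of values is $O(Q^{N-\Sigma_k})$, where $\Sigma_k$ is the least sum of $k$ of the differences $t_i-e_j$. Table \eqref{eq:table} gives, for $k=1,2,\dots$,
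$$\begin{array}{c|l|l}
&\text{lower bounds for }\Sigma_k&\text{largest }N_\M\\\hline
G_2&2&1\\
F_4&3,7,12&1,4,9\\
E_6&2,5,10,15,21&1,3,6,12,20\\
E_7&1,4,9,14,20&1,3,6,12,20\\
E_8&2,10,19,28,38,49,71&1,3,6,12,20,36,63
\end{array}$$
Only $l=1$ in type $E_7$ is left. There we use a single $\chi_i$ with $t_i\le d/r=19$. Its leading form is definite on real lines, so (B) applies. The exponent is at most $17$, while $N-N_\M\ge27$.
\end{proof}

\subsection{The volume of a conjugacy class}
Absolute values are extended to $\bar K_v$. The next lemma is a variant of the usual bound for volume in terms of degree (compare \cite{Oe}).

\begin{Lemma}\label{l:degree}
Let $\mathrm Y$ be a smooth affine $K_v$-variety of dimension $k$, and let $E/K_v$ be a finite extension. Let $y_1,\dots,y_k$ be rational functions on $\mathrm Y$ over $E$. For $b_j\in|E^\times|_v$,
$$\int_{\{|y_j|_v\le b_j\text{ for all }j\}\subset\mathrm Y(K_v)}|dy_1\wedge\dots\wedge dy_k|_v\ll b_1\cdots b_k.$$
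The constant depends only on $[E:K_v]$, the ambient dimension, and the degrees of $\mathrm Y$ and the $y_j$.
\end{Lemma}

\begin{proof}
Rescale so that $b_j=1$. Expand each $y_j$ in an integral basis of $E/K_v$, or in the basis $1,i$ if the extension is $\mathbb C/\mathbb R$. The components are rational functions over $K_v$ of bounded degree, and they have absolute value at most $1$ on the domain. The form is a combination, with bounded coefficients, of $O(1)$ wedge products of their differentials. Each product has bounded integral, by the change of variables formula and B\'ezout's bound for the isolated points of a fibre.
\end{proof}

\begin{Lemma}\label{l:oneclass}
Let $\X$ be a geometric conjugacy class that meets $\Gamma_b$ and has centraliser $\M\ne\G$. Then
$$\sum_{\gamma\in\Gamma_b\cap\X}\Xi(\gamma_w)\ll_\delta Q^{N_\M-N+\delta}.$$
\end{Lemma}

\begin{proof}
\emph{Reduction to local volumes.} Let $F$ be $\Xi$ times the indicator of the adelic set that defines $\Gamma_b$, with its constants enlarged. Conjugating by a fixed neighbourhood of the identity bounds our sum by a multiple of
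$$\int_\Upsilon\sum_{\gamma\in\X(K)}F(g^{-1}\gamma g)\,dg.$$
On unfolding, each rational class contributes its orbital integral times the Tamagawa number of $\G_\gamma$. An adelic class contains at most $|\ker^1(K,\G_\gamma)|$ rational classes. The product of this number with the Tamagawa number is $|\operatorname{Pic}\G_\gamma|=O(1)$, by \cite{San,K2}. The sum is therefore at most a constant times
\begin{equation}\label{eq:mass}
L(1)\prod_vL_v(1)^{-1}\int_{\X(K_v)}F_v\,|\omega_0|_v.
\end{equation}
Here $\omega_0$ is an invariant top form on $\X$ over $K$. The function $L(s)$ is the Artin $L$-function of the character group of $\G_\gamma$, with $L_v=1$ at Archimedean places. It has no pole at $1$, since $\G$ is anisotropic.

Choose $t\in\mathrm T\cap\X$, and a number field $E$ of bounded degree over which $t$ is rational and $\mathrm T$ splits. Let $\M\mathrm U$ be a parabolic subgroup whose Levi factor is the centraliser of $t$, and let $\mathrm U^-$ be the opposite radical. We may take it to be standard. The map
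$$(\bar n,u)\mapsto\bar n\,tu\,\bar n^{-1}$$
is an open immersion of $\mathrm U^-\times\mathrm U$ into $\X$. Writing $tu=ntn^{-1}$, we see that
\begin{equation}\label{eq:form}
\omega_\X:=\rho(t)\,d\bar n\wedge du=\pm\rho(t)\prod_{\alpha\text{ in }\mathrm U}(1-\alpha(t)^{-1})\,d\bar n\wedge dn
\end{equation}
is invariant. So it is an $E^\times$-multiple of $\omega_0$. By the product formula for $E$, it suffices to bound the local integrals of $|\omega_\X|$ for every extension of $v$ to $E$.

The Weyl translates of this chart, restricted to $\|\bar n\|\le C_v$, cover $\X(\bar K_v)$. Their coordinates are rational functions of bounded degree, so Lemma \ref{l:degree} applies to them.

\emph{Places $v\ne w$.} On the support of $F_v$ we have $|\rho(t)|\le C_v$ and $\|u-e\|\le C_v\epsilon_v$. The local integral is therefore $O(\epsilon_v^{N-N_\M})$.

Call $v$ exceptional if $v\in R$, or $\epsilon_v<1$, or $v$ divides $\prod_{\alpha(t)\ne1}(1-\alpha(t))\in K^\times$. The product of the $q_v$ over the exceptional finite places is at most $Q^C$. Hence bounded factors at these places cost $O(Q^\delta)$ in total.

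At any other place, $\X\cap\G(O_v)$ is a single $\G(O_v)$-orbit with connected reductive stabiliser over $O_v$, by \cite[Proposition 7.1]{K1}. Also \eqref{eq:form} is a unit form there. The local integral equals
$$q_v^{-\dim\X}\,|\G(k_v)|/|\G_\gamma(k_v)|=L_v(1)\big(1+O(q_v^{-2})\big).$$
The splitting field of the character group has bounded degree and ramifies only at exceptional places. Artin induction and the Brauer--Siegel theorem give $L(1)\ll Q^\delta$.

\emph{The place $w$.} Let $V_\rho$ be the representation of highest weight $\rho$, so that $\|g\|_{V_\rho}\asymp e^{\rho(a(g))}$. In view of the bound for $\Xi$, it remains to show that
\begin{equation}\label{eq:wvol}
\int_{\|g\|_{V_\rho}\le Y}|\omega_\X|\ll Y(\log Q)^C\qquad(1\le Y\le Q^C).
\end{equation}
Put $m=\dim\mathrm U$. Use Bott--Samelson coordinates $u\dot s=g_1\cdots g_m$, where $g_j=x_{i_j}(a_j)\dot s_{i_j}$ and $s=s_{i_1}\cdots s_{i_m}$ is the Weyl element attached to $\mathrm U$. Then $du=\pm da_1\cdots da_m$.

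Let $y_j$ be the diagonal coefficient of $g_j\cdots g_m$ at the highest weight vector of $V_\rho$, and put $y_{m+1}=1$. Since $\rho$ takes the value $1$ on simple coroots,
$$a_j':=y_j/y_{j+1}=\pm a_j+(\text{a function of }a_{j+1},\dots,a_m).$$
This triangularity appears in Knutson \cite{Kn}.

On our domain $|a_j|\le Z:=Q^C$ and $|\rho(t)|\le Q^C$. Moreover $\rho(t)y_1=\rho(t)\prod a_j'$ is a matrix coefficient of $tu$, so its absolute value is $O(Y)$. Split the domain according to the dyadic size of each $a_j'$ in $[Q^{-C'},Z]$, with one further class at each end. This gives $O((\log Q)^m)$ pieces.

On each piece apply Lemma \ref{l:degree}, using the coordinate $a_j$ if $|a_j'|>Z$ and $a_j'$ otherwise. The Jacobian is $\pm1$. If no $a'_j$ lies in the lowest class, the integral is $O(Y)$. In the other case it is $O(|\rho(t)|Z^mQ^{-C'})$, which is $O(1)$ for large $C'$. This proves \eqref{eq:wvol}, and \eqref{eq:mass} gives the lemma.
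\end{proof}

\subsection{The spectral consequence}

\begin{Theorem}[density estimate]\label{th:density}
Uniformly in $x\in\cO(1)$ and in the scale,
$$\int Q^{d\,\varsigma(\nu)}\,dm_{x,x}(\nu)\ll_\delta Q^\delta.$$
\end{Theorem}

\begin{proof}
Let $\lambda\in\Lambda$ be nonzero, symmetric and dominant. Put $b=d\lambda/\rho(\lambda)$ and $J=\lfloor d\log Q/(2\rho(\lambda))\rfloor$. The functions $P_{j\lambda}$ are real on unitary parameters and bounded by $|W_w|$ on tempered ones. For $j\le J$, inequality \eqref{eq:pretrace} and Lemmas \ref{l:classes} and \ref{l:oneclass} give
$$\int P_{j\lambda}^2\,dm_{x,x}\ll\sum_{\gamma\in\Gamma_b}\Xi(\gamma_w)\ll Q^\delta.$$
Tur\'an's second main theorem on power sums \cite[Chapter 5]{Mo} gives
$$\max_{J-|W_w|<j\le J}|P_{j\lambda}(\nu)|\gg J^{-|W_w|}\max_{\lambda'\in W_w\lambda}e^{J\operatorname{Re}\nu(\lambda')}.$$
Now sum over the finitely many $\lambda$ needed to compute $\varsigma$.
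\end{proof}

\section{Amplification}\label{sec:amp}

For $g\in\G$ let $\iota(g)$ be conjugation by $\Ad g$ on $\operatorname{End}(\mathfrak g)$. The image of $\iota$ is a copy of the adjoint group, closed in the space of matrices. We call $x$ \emph{$H$-resonant} if there are $\sigma\in\G(\bar K)$, with $\iota(\sigma)$ defined over $K$, and numbers $H_v\ge1$, with $\prod_vH_v\le H$, such that
\begin{equation}\label{eq:res}
\|\iota(\sigma)\|_v\le H_v\quad(v\in V_K),\qquad\|\iota(\sigma)-\iota(x_v)\|_v\le H_v\epsilon_v\quad(v\ne w).
\end{equation}

\begin{Prop}\label{p:amp}
Let $L=Q^\eta$, where $\eta>0$ is sufficiently small and $Q$ is large in terms of $\eta$. Then either $x$ is $L^C$-resonant, or $m_{x,e}$ has total variation $O(L^{-c})$. The constants $C$ and $c$ do not depend on $\eta$.
\end{Prop}

The amplifier rests on a Hecke relation of the kind used by Iwaniec and Sarnak \cite{IS}. The passage from approximate to exact algebraic relations follows the treatment of Hecke returns in \cite{BL,SV}.

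\begin{proof}
Assume that $x$ is not $L^C$-resonant. The total variation is the supremum of $|\langle\mathcal M\Psi_x,\Psi_e\rangle|$ over the spectral multipliers $\mathcal M$ at $w$ of norm at most $1$. We extend $\mathcal M$ by zero on the complement of the $U_w$-invariant vectors. It commutes with $G_v$ for all $v\ne w$.

\emph{Step 1: the amplifier.} Let $\Sigma=R\cup\{v:\epsilon_v<1\}$. We may take $x_v=e$ outside $\Sigma$. Let $\cL$ be the set of places $\ell\notin\Sigma$ with $L\le q_\ell\le2L$ at which $\G$ splits. Then $|\cL|\gg L/\log L$.

Let $D_\ell$ be the $\G(O_\ell)$-double coset of the coroot of the highest root, evaluated at a uniformiser. It is stable under inversion and has volume $|D_\ell|\ge L$. Put $t_\ell=|D_\ell|^{-1/2}1_{D_\ell}$. Then
$$t_\ell*t_\ell=1_{\G(O_\ell)}+t_\ell',$$
where $t_\ell'\ge0$ vanishes on $\G(O_\ell)$. Harish-Chandra's bound is uniform in $\ell$ (see \cite[\S3.2]{GGN}) and gives $\|t_\ell*t_\ell\|_2\ll L^\delta$. With $T_\ell=\pi(t_\ell)$ and $T_\ell'=\pi(t_\ell')$, we have
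\begin{equation}\label{eq:amp}
|\cL|\,\langle\mathcal M\Psi_x,\Psi_e\rangle=\sum_\ell\langle\mathcal MT_\ell\Psi_x,T_\ell\Psi_e\rangle-\Big\langle\mathcal M\sum_\ell T'_\ell\Psi_x,\Psi_e\Big\rangle.
\end{equation}

Put $\Omega=\prod_{v\in\Sigma\setminus\{w\}}\cO_v(1)$. Let $\Delta_{\ell\ell'}$ consist of the rational elements that are integral outside $R\cup\{\ell,\ell'\}$ and lie in a fixed large compact subset of $G_R$. Let $t\ge0$ be a spherical function of compact support at $\ell,\ell'$, stable under inversion. For $g\in\Omega^{-1}\Omega$, formula \eqref{eq:unfold} gives
\begin{equation}\label{eq:kernel}
0\le\langle\pi(t)\Psi_x,\pi(g)\Psi_x\rangle\ll\sum_{\gamma\in\Delta_{\ell\ell'}}t(\gamma)\,1\big[x^{-1}\gamma x\in g\cO^+\text{ on }\Sigma\setminus\{w\}\big].
\end{equation}
All elements $\gamma$ that occur below have height at most $L^C$. As $\eta$ is small, the product formula shows that at most one of them satisfies the condition for a given $g$. For $g=e$ it is the identity. Therefore
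$$\|T_\ell\Psi_x\|\ll1,\qquad\Big\|\sum_\ell T_\ell'\Psi_x\Big\|^2\ll|\cL|L^{\delta}.$$
This disposes of the last term of \eqref{eq:amp}.

\emph{Step 2: averaging.} Put $u_{\ell,g}=\pi(g)T_\ell\Psi_x$ and $u'_{\ell,g}=\pi(g)T_\ell\Psi_e$. Give $\Omega$ the normalised Haar measure. The first sum in \eqref{eq:amp} equals
$$\sum_\ell\int_\Omega\langle\mathcal Mu_{\ell,g},u'_{\ell,g}\rangle\,dg.$$

Let $0<\xi<1$. Let $A$ be the operator of averaging over the product of the following sets: $\cO_v(\epsilon_v)$ at finite $v\ne w$, and $\cO_v(\xi\epsilon_v)$ at Archimedean $v\ne w$. At $w$ use $U_w$ if $w$ is finite, and $\cO_w(\xi)$ otherwise. Since $\Upsilon$ is compact, $\|A\|_{HS}^2\ll Q^d\xi^{-C}$.

Pointwise, $|Au_{\ell,g}-u_{\ell,g}|\ll\xi^{1/2}\pi(g)T_\ell\Psi_x^+$, where $\Psi_x^+$ is built from a larger bump function. By Step 1 this difference has norm $O(\xi^{1/2})$. The Cauchy--Schwarz inequality now bounds the first sum in \eqref{eq:amp} by a multiple of
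\begin{equation}\label{eq:hs}
|\cL|\xi^{1/2}+Q^{d/2}\xi^{-C}\|\mathcal R\|_{HS},\qquad\mathcal R=\sum_\ell\int_\Omega u_{\ell,g}\otimes\overline{u'_{\ell,g}}\,dg.
\end{equation}

Expand $\|\mathcal R\|_{HS}^2$ and apply \eqref{eq:kernel} both at $x$ and at $e$. A translate of $\cO^+$ has measure $O(Q^{-d})$, so
\begin{equation}\label{eq:pairs}
\|\mathcal R\|_{HS}^2\ll Q^{-d}\sum_{\ell,\ell'}N_{\ell\ell'},\qquad N_{\ell\ell'}=\sum_{(\alpha,\beta)}(t_\ell*t_{\ell'})(\alpha)\,(t_\ell*t_{\ell'})(\beta).
\end{equation}
The last sum runs over $\alpha,\beta\in\Delta_{\ell\ell'}$ in the support of $t_\ell*t_{\ell'}$ such that $x^{-1}\beta x\in\alpha\cO^+$ on $\Sigma\setminus\{w\}$. In such a pair each member determines the other.

A coset of the maximal compact subgroup at $\ell,\ell'$ contains $O(1)$ elements of $\Delta_{\ell\ell'}$. Hence $N_{\ell\ell}\ll\|t_\ell*t_\ell\|_2^2\ll L^\delta$. For $\ell\ne\ell'$, the quantity $N_{\ell\ell'}$ is the number of pairs divided by $|D_\ell||D_{\ell'}|$.

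\emph{Step 3: the elements $\alpha$ lie on a hypersurface.} Suppose that the operators $\Ad\alpha$ span $\operatorname{End}(\mathfrak g)$. Choose a basis $\Ad\alpha_i$ among them. Let $\mathbf A$ and $\mathbf B$ be the matrices with columns $\Ad\alpha_i$ and $\Ad\beta_i$. The matrix $\mathbf B\mathbf A^{-1}$ satisfies the inequalities \eqref{eq:res} in place of $\iota(\sigma)$, with
$$H_v=C_v\max(1,\|\mathbf A\|_v,\|\mathbf B\|_v)\max(1,\|\mathbf A^{-1}\|_v),\qquad\prod_vH_v\le L^C.$$
Let $F$ be one of finitely many equations defining $\iota(\G)$. Then
$$\prod_v|F(\mathbf B\mathbf A^{-1})|_v\le L^CQ^{-1}<1,$$
so $F(\mathbf B\mathbf A^{-1})=0$. Thus $\mathbf B\mathbf A^{-1}=\iota(\sigma)$ for some $\sigma$, and $x$ is $L^C$-resonant, contrary to assumption.

So a nonzero linear form vanishes on all $\Ad\alpha$. By Burnside's theorem it does not vanish identically on $\Ad\G$.

\emph{Step 4: few elements lie on a hypersurface.} Let $\ell\neq\ell'$. Let $\mathcal U\subset\G(\A)$ be the product of the groups $\G(O_v)$ and of balls of small radius $\zeta$ at the Archimedean places. Replace the components of the elements $\alpha$ at $\ell,\ell'$ by $e$, and thicken the resulting set by $\mathcal U$. By Step 3 we obtain a bounded set $\mathcal V$ lying near a hypersurface of bounded degree. Its measure is $O(\zeta^c)$.

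Pair the periodisations of $1_{\mathcal U}$ and $1_{\mathcal V}$ through the averaging operator of $D_\ell D_{\ell'}$. The spectral gap gives
$$N_{\ell\ell'}\vol(\mathcal U)\ll\vol(\mathcal U)\vol(\mathcal V)+L^{-c}.$$
Taking $\zeta$ to be a small negative power of $L$, we get $N_{\ell\ell'}\ll L^{-c}$.

Finally \eqref{eq:amp}, \eqref{eq:hs} and \eqref{eq:pairs} give
$$|\langle\mathcal M\Psi_x,\Psi_e\rangle|\ll L^{-1/3}+\xi^{1/2}+\xi^{-C}L^{-c}.$$
Choose for $\xi$ a small negative power of $L$.
\end{proof}

\section{Approximation at resonant points}\label{sec:res}

\begin{Prop}\label{p:res}
There is $c_0>0$ with the following property. If $x$ is $H$-resonant and $H\ge\log Q$, then some $z\in\G(K)\cap x\cO^+$ satisfies
$$z_w\in B_\mu\big((1-c_0)\,d\log Q+C\log H\big).$$
\end{Prop}

The proof occupies this section. We choose rational values for the conjugacy invariants of $\sigma^{-1}z$, find a rational point with these invariants, and move it into place.

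We may enlarge the $H_v$ as long as their product stays below $H^C$. So assume that $H_v\in|K_v^\times|_v$, and that $H_v\ge2$ for $v\in R$. The constants $C_v$ are then absorbed into powers of $H_v$. Call $v$ \emph{good} if $H_v=1$.

\subsection{Twisted class functions}
The morphism $\iota$ is finite, so the entries of $\sigma$ have bounded degree and height at most $H^C$. The Galois conjugates of $\sigma$ differ from it by central elements. Hence, for each block, the span of the functions $\chi_i(\sigma^{-1}\,\cdot)$ is defined over $K$.

Take the reduced echelon bases of these spans inside a fixed finite-dimensional translation-invariant subspace of $K[\G]$. We obtain a $K$-morphism
$$f^\sigma(g)=\Theta\,\chi(\sigma^{-1}g),$$
where $\Theta$ is block diagonal, with entries of bounded degree and height at most $H^C$. Enlarge the $H_v$ so that $\sigma^{\pm1}$ and $\Theta^{\pm1}$ have norm at most $H_v$ at every place above $v$. The action
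$$g*z=\sigma g\sigma^{-1}zg^{-1}$$
is defined over $K$ and preserves $f^\sigma$.

\begin{Lemma}\label{l:local}
For a sufficiently large constant $C_1$ the following hold.
\begin{enumerate}
\item[(a)] If $v\ne w$ and $\epsilon_v\ge H_v^{-C_1}$, then $f^\sigma(x_v\cO_v(\epsilon_v))$ contains a cube of radius $H_v^{-C}$. For good $v$ this cube is $O_v^r$.
\item[(b)] If $v\ne w$ and $\epsilon_v<H_v^{-C_1}$, then some central translate $\sigma_v$ of $\sigma$ lies in $G_v$ and satisfies $\|\sigma_v^{-1}x_v-e\|_v\le H_v^C\epsilon_v$. The set $\Pi(\sigma_v^{-1}x_v\cO_v(\epsilon_v))$ contains a product of balls of radii $H_v^{-C}\epsilon_v^{e_j}$.
\item[(c)] If $s\in K_w$ and $|s|_w\ge H_w^{C_1}$, then $f^\sigma(\cO_w(1)\mu(s))$ contains a product of balls whose radius on the block $B$ is $H_w^{-C}\min_{i\in B}|s|_w^{\varpi_i(\mu)}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $H_v>1$ we use two standard facts. First, let $J$ belong to a fixed finite-dimensional space of regular functions. A jet of bounded order determines $J$, so its supremum on a ball of radius $H_v^{-C}$ in a fixed bounded region is at least $H_v^{-C'}\|J\|_v$. Second, consider an analytic map whose Taylor coefficients of order $k$ are at most $H_v^{C(k+1)}$. If a maximal minor of its derivative is at least $H_v^{-C}$ at a point, then by Newton's method the image of the $H_v^{-C}$-neighbourhood of that point contains a cube of radius $H_v^{-C'}$.

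(a) For $H_v>1$, apply these facts to a nonzero maximal minor of the derivative of $\chi$, translated by $\sigma^{-1}x_v$. For good $v$ we have $\epsilon_v=1$, and the reduction of $f^\sigma$ is geometrically isomorphic to that of $\chi$. The smooth points of each fibre form a homogeneous space of $\G$ over $k_v$. It has a rational point by Lang's theorem, and Hensel's lemma lifts that point.

(b) By \eqref{eq:res}, the point $\iota(\sigma^{-1}x_v)$ is $K_v$-rational and lies within $H_v^C\epsilon_v$ of the identity. As $\iota$ is \'etale onto its image, this point lifts to some $y\in G_v$ that is equally close to $e$. Put $\sigma_v=x_vy^{-1}$.

Fix \'etale coordinates at $e$. Choose $s\in K_v$ with $|s|_v=H_v^C\epsilon_v$, and consider the map
$$Y\mapsto\big(s^{-e_j}\Pi_j(sY)\big)_j=p(Y)+O(s).$$
The set $y\cO_v(\epsilon_v)$ corresponds to a subset of the unit ball containing a ball of radius $H_v^{-C}$.

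If $H_v>1$, a maximal minor of the derivative of $p$ is at least $H_v^{-C'}$ somewhere in the middle of that ball. This dominates the error $O(s)$ when $C_1$ is large, and the second fact applies. If $v$ is good, then $Y$ ranges over $\mathfrak g(O_v)$ and the map reduces to $p$. The regular elements in each fibre of $p$ are smooth points and form one geometric orbit \cite{Kos}. By Lang's theorem and Hensel's lemma, the image is $O_v^r$.

(c) Write $\chi_i(g\mu(s))=s^{\varpi_i(\mu)}\chi_i(g;s^{-1})$, where the last factor is polynomial in $s^{-1}$. On a maximal torus containing $\mu$, the function $\chi_i(\cdot\,;0)$ has highest weight $\varpi_i$. So these $r$ functions are algebraically independent.

The matrix $D_s=\Theta\operatorname{diag}(s^{\varpi_i(\mu)})\Theta^{-1}$ is $K_w$-rational, since the local Galois group preserves the numbers $\varpi_i(\mu)$. We have
$$D_s^{-1}f^\sigma(g\mu(s))=\Theta\chi(\sigma^{-1}g;0)+O(H_w^C|s|_w^{-1}),$$
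and likewise for derivatives. By the two facts, the image of $\cO_w(1)$ under the left side contains a cube of radius $H_w^{-C}$. Now apply $D_s$.
\end{proof}

\subsection{Choice of the invariants}
We need one auxiliary place. Let $E$ be a Galois number field of bounded degree that splits $\G$ and contains the entries of $\sigma$. We can take its discriminant $D_E$ to be at most $H^C$. For $Y\ge(2D_E)^C$, at least $Y^{1/2}$ primes up to $Y$ split completely in $E$, by \cite{TZ}. So there is a good place $v_0$, split in $E$, with $\epsilon_{v_0}=1$ and $q_{v_0}\le H^C$.

Choose a regular $\bar Y\in\mathfrak g(k_{v_0})$ whose centraliser is a Coxeter torus. Consider the elements $u\in\cO_{v_0}(q_{v_0}^{-1})$ that have image $\bar Y$ in the first congruence quotient. They are regular semisimple and topologically unipotent, and their centralisers are anisotropic. By Hensel's lemma their image under $\Pi$ contains a product of balls of radii $q_{v_0}^{-e_j-1}$. We treat $v_0$ as in case (b), with $\sigma_{v_0}=\sigma$ and with these balls.

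By Proposition \ref{p:tri}, there is $c_0>0$ such that $(1-c_0)\,d\,\varpi_i(\mu)/\rho(\mu)\ge e_B$ for all $i\in B$. Here $e_B$ is the largest order $e_j$ in the block $B$. Choose $s\in K_w$ with
$$|s|_w^{\rho(\mu)}\asymp Q^{(1-c_0)d}H^{C_2},$$
where $C_2$ is large.

We now choose $\mathbf c\in K^r$ one block at a time, in the order of the triangular system. In cases (a) and (c) we require the block to lie in the balls of Lemma \ref{l:local}.

In case (b), the value $\mathbf c$ of $f^\sigma(g)$ determines the values $f_j(\sigma_v^{-1}g)$. It does so through a block diagonal $K_v$-linear map which, together with its inverse, has norm at most $H_v^C$. Suppose that the earlier blocks have been chosen so that the corresponding $\Pi_j$ lie in the prescribed balls. The system is triangular and all the values $f_j$ involved are bounded by $C_v$. So the same will hold for the block $B$ provided that $\mathbf c_B$ lies in a certain cube of radius $H_v^{-C}\epsilon_v^{e_B}$. At $v_0$ the radius is $q_{v_0}^{-C}$.

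Each coordinate of $\mathbf c_B$ is thus confined to a box of size at least
$$H^{-C}Q^{-e_B}\min_{i\in B}|s|_w^{\varpi_i(\mu)}.$$
For large $C_2$ this box contains an element of $K$, so $\mathbf c$ exists.

Let $\X=\{f^\sigma=\mathbf c\}$. We have shown that $\X$ has an adelic point $(z_v)$ with
$$z_v\in x_v\cO_v(\epsilon_v)\quad(v\ne w),\qquad z_w\in\cO_w(1)\mu(s),\qquad z_{v_0}=\sigma u,$$
where $u$ is as above. Since $u$ is regular semisimple, $\X$ is a homogeneous space for the action $*$. Its stabilisers are tori, and they are anisotropic at $v_0$.

\subsection{Passage to a rational point}
Borovoi \cite[\S7]{Bo} proved the Hasse principle for homogeneous spaces of simply connected groups whose stabiliser is a torus that is anisotropic at some place. So $\X$ has a $K$-point. Let $\mathrm T'$ be its stabiliser, and let $\Gamma_K$ be the absolute Galois group. Tate--Nakayama duality (see \cite[\S\S1--2]{K1}) gives an exact sequence
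$$H^1(K,\mathrm T')\to\bigoplus_vH^1(K_v,\mathrm T')\to X_*(\mathrm T')_{\Gamma_K}.$$
As $\mathrm T'$ is anisotropic at $v_0$, the summand at $v_0$ is the full group of local coinvariants. It therefore surjects onto the last term.

Hence some global class agrees with the class of $z_v$ for every $v\ne v_0$. Its image in $H^1(K,\G)$ is trivial at the Archimedean places, so it is trivial by the Hasse principle for $\G$ \cite[Theorem 6.6]{PR}. We obtain $z'\in\X(K)$ lying in $G_v*z_v$ for all $v\ne v_0$.

At $v_0$ the element $\sigma^{-1}z'$ is topologically unipotent. It lies in an Iwahori subgroup, and so it is conjugate into $\G(O_{v_0})$. Replace $z_{v_0}$ by an integral point of $G_{v_0}*z'$. Lang's theorem provides integral conjugators at almost all places. Thus $(z_v)=g*z'$ for some $g\in\G(\A)$.

Since $\Upsilon$ is compact, we may change $z'$ within its rational orbit so that $g$ lies in a fixed compact set, integral outside $R$. Apply the polynomial bound \eqref{eq:ggn} with $S=V_K\setminus\{w\}$. It gives $\gamma\in\G(K)$ such that $k=\gamma g^{-1}$ satisfies
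$$k_v\in\cO_v(H_v^{-C_3})\quad(v\ne w),\qquad\|k_w\|_w\le H^C,$$
where $C_3$ is as large a constant as we wish. Put $z=\gamma*z'=(k_v*z_v)_v$.

In case (a), including the place $v_0$, we have $k_v*z_v\in z_v\cO_v(\epsilon_v)$ directly. In case (b) we use
$$\sigma_v^{-1}(k_v*z_v)=k_v(\sigma_v^{-1}z_v)k_v^{-1},\qquad\|\sigma_v^{-1}z_v-e\|_v\le H_v^C\epsilon_v.$$
The conjugation moves $\sigma_v^{-1}z_v$ by at most $H_v^{C-C_3}\epsilon_v$. So $z\in x\cO^+$. At $w$, the element $z$ is a product of $\mu(s)$ with elements of norm at most $H^C$. This proves Proposition \ref{p:res}.\qed

\section{Proof of the main results}\label{sec:proof}

\subsection{A signed Hecke operator}
Replace $\mu$ by a positive multiple lying in $\Lambda$, and put $u_1=e^{\rho(\mu)}>1$. The next lemma is where we use the symmetry of $\mu$ on the spectral side.

\begin{Lemma}\label{l:real}
There is $\kappa>0$ with the following property. Let $\nu$ be unitary, $\mu'\in W_w\mu$ and $u=e^{\nu(\mu')}$. Then $u_1^{-1}\le|u|\le u_1^{\varsigma(\nu)}$. Moreover, either $u$ is real or $|u|\le u_1^{(1-\kappa)\varsigma(\nu)}$.
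\end{Lemma}

\begin{proof}
The first assertion follows from the definition of $\varsigma$, since $-\mu\in W_w\mu$ and $\varsigma(\nu)\le1$. As $-\bar\nu\in W_w\nu$, we also have $\bar u=e^{\nu(\mu'')}$ for some $\mu''\in W_w\mu$. If $\mu''=\mu'$, then $u$ is real.

Suppose that $\mu''\ne\mu'$. On $W_w\mu$ the functional $\rho$ attains its maximum only at $\mu$. Hence $\rho((\mu'+\mu'')^+)\le2(1-\kappa)\rho(\mu)$ for a fixed $\kappa>0$. It follows that
$$|u|^2=e^{\operatorname{Re}\nu(\mu'+\mu'')}\le u_1^{2(1-\kappa)\varsigma(\nu)}.\qedhere$$
\end{proof}

\begin{Lemma}\label{l:poly}
Let $0<\varsigma_1<\varsigma_0$, and put $\vartheta=(1-u_1^{-2\varsigma_0})/(1-u_1^{-2})<1$. For a sufficiently large integer $k$, define
$$\phi(u)=u^k\,\frac{1-u^{-2}}{1-u_1^{-2}},\qquad\Phi_j(\nu)=\sum_{\mu'\in W_w\mu}\phi\big(e^{\nu(\mu')}\big)^j.$$
Then $\Phi_j(\rho)\sim u_1^{kj}$ as $j\to\infty$, and for unitary $\nu$,
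$$|\Phi_j(\nu)|\ll\begin{cases}u_1^{2\varsigma_1kj}&\text{if }\varsigma(\nu)\le\varsigma_1,\\\vartheta^j\,u_1^{\varsigma(\nu)kj}&\text{if }\varsigma_1\le\varsigma(\nu)\le\varsigma_0.\end{cases}$$
\end{Lemma}

\begin{proof}
In the range of Lemma \ref{l:real} we have $|\phi(u)|\le C|u|^k$. For large $k$ this gives the first bound. It also shows that at $\nu=\rho$ the terms with $\mu'\ne\mu$ have $|\phi|\le u_1^k/2$, whereas $\phi(u_1)=u_1^k$.

Now let $\varsigma=\varsigma(\nu)\in[\varsigma_1,\varsigma_0]$. If $|u|\le u_1^{(1-\kappa)\varsigma}$, then for large $k$,
$$|\phi(u)|\le Cu_1^{-k\kappa\varsigma_1}u_1^{k\varsigma}\le\vartheta u_1^{k\varsigma}.$$
Otherwise $u$ is real and $1\le|u|\le u_1^{\varsigma}$. Then $0\le1-u^{-2}\le1-u_1^{-2\varsigma_0}$, and the same bound holds.
\end{proof}

\subsection{Approximation at every point}

\begin{proof}[Proof of Theorem \ref{th:cartan}]
Apply Proposition \ref{p:amp} with a small fixed $\eta$. If $x$ is $Q^{C\eta}$-resonant, Proposition \ref{p:res} gives the theorem with $c=c_0/2$, provided that $\eta$ is small enough. So assume that $m_{x,e}$ has total variation $O(Q^{-\eta_1})$, where $\eta_1>0$ is fixed.

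Choose $\varsigma_1\le\eta_1/(4d)$, and then $k$ as in Lemma \ref{l:poly}. Let $0<c<1/4$, and let $j$ be the largest integer with $u_1^{kj}\le Q^{(1-2c)d}$. The function $\Phi_j$ is a linear combination of the $P_{i\mu}$ with $0<i\le kj$.

Suppose that no $z\in\G(K)\cap x\cO^+$ has $z_w\in B_\mu((1-c)d\log Q)$. Then the sum in \eqref{eq:pretrace} is empty, so $\int\Phi_j\,dm_{x,e}=0$. Separate the trivial representation from the rest. By \eqref{eq:meas}, Lemma \ref{l:poly} and Theorem \ref{th:density},
$$Q^{-2cd}\ll Q^{2d\varsigma_1-\eta_1}+\vartheta^j\int Q^{d\,\varsigma(\nu)}\,d|m_{x,e}|(\nu)\ll Q^{-\eta_1/2}+\vartheta^jQ^\delta.$$
We have $j\ge d\log Q/(2k\log u_1)-1$. So $\vartheta^j\ll Q^{-\eta_2}$, with $\eta_2>0$ independent of $c$. If $c$ and $\delta$ are small enough, this is a contradiction for large $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Consider $w\in V_K\setminus S$ with $G_w$ noncompact. Let $\lambda_w(b)$ be the largest value at $b$ of a weight of the defining representation. Then $\log\|g\|_w=\lambda_w(a(g))+O(1)$. Let $\mathfrak a_w$ be the maximum of $2\rho(b)$ over dominant $b$ with $\lambda_w(b)\le1$.

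Since $V_K\setminus S$ is finite, the Cartan decomposition shows that the height ball of radius $h$ in $G_{V_K\setminus S}$ has volume $O(h^{\max_w\mathfrak a_w+\delta})$. By \cite[Lemma 6.1]{GGN}, such volumes bound the number of rational points. So we can choose $w$ with $\mathfrak a_w\ge\mathfrak a_S$.

The vectors $b$ that attain $\mathfrak a_w$ form a rational polytope. By self-duality it is stable under the opposition involution. It therefore contains a symmetric rational point, and we let $\mu$ be an integral multiple of that point. As $\lambda_w$ is convex and Weyl invariant, $\|g\|_w\ll e^{2t/\mathfrak a_w}$ on $B_\mu(t)$.

Given $x$, $S'$ and $\epsilon$, put $x_v=e$ and $\epsilon_v=1$ for $v\notin S'\cup\{w\}$. Shrink $\epsilon_v$ by a constant factor at finitely many places depending on $\Omega$. We can do this so that $Q$ is large and $z\in x\cO(\epsilon)$ implies the required inequalities and integrality conditions. Theorem \ref{th:cartan} then gives an admissible $z$ with
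$$\height(z)\ll_\Omega Q^{2(1-c)d/\mathfrak a_w}\le Q^{2(1-c)d/\mathfrak a_S}.$$
The theorem follows with $\theta=2(1-c)$.
\end{proof}

\section*{Notation}
{\small
\begin{tabular}{ll}
$d,\ r,\ N$&dimension, absolute rank and number of positive roots of $\G$\\
$Q$&the product of the $\epsilon_v^{-1}$\\
$w,\ R$&the place of the denominators, and a fixed finite set of places\\
$\cO(\epsilon),\ \cO^+$&the neighbourhood attached to a scale, and a bounded enlargement\\
$B_\mu(t)$&the ball in $G_w$ in the direction $\mu$\\
$\varsigma(\nu)$&the size of $\operatorname{Re}\nu$ relative to $\rho$\\
$\Psi_x,\ m_{x,x'}$&the bump function at $x$, and its spectral measures at $w$\\
$\chi_i,\ f_j,\ \Pi_j,\ e_j$&class functions and orders of vanishing, see \S\ref{sec:class}\\
$\sigma,\ H_v$&the data of a resonant point, see \eqref{eq:res}
\end{tabular}}

\end{document}
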